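\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\uu}{\mathfrak u}
\newcommand{\cc}{\mathfrak c}
\newcommand{\ag}{\mathfrak a}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Oc}{\mathcal O}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cp}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
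\newtheorem{example}[thm]{Example}

\begin{document}

\title{\Large\bf Symplectic leaves of classical $\Wc$-algebras\\ and $\Theta$-positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the classical $\Wc$-algebra of an arbitrary nilpotent element in an arbitrary
real or complex simple Lie algebra. We prove that monodromy identifies its symplectic leaves
with the conjugacy classes of the simply connected group if and only if the Slodowy slice
is not contained in the cone of a $\Theta$-positive structure of Guichard and Wienhard.
In that case each leaf is weakly homotopy equivalent to an affine coadjoint orbit.
In the positive cases we give complete invariants for deformations of potentials with
fixed monodromy.
\end{abstract}

\section{Introduction}

Let $\{e,h,f\}$ be an $\mathfrak{sl}_2$-triple in a simple Lie algebra $\g$.
The \emph{classical $\Wc$-algebra} $\Wc(\g,f)$ consists of the differential polynomials on
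the space $\Mc$ of loops in the Slodowy slice $f+\g^e$, and it makes $\Mc$ a Poisson
manifold. The construction is due to Drinfeld and Sokolov \cite{ds} for principal $f$;
see \cite{dskv} and \cite{fortw} for the general case. Molev and Ragoucy \cite{mr} found
determinant formulas for the generators of the principal algebras of types $A$, $B$, $C$,
$D$ and $G$. These descriptions are local. The basic global problem is to find the
symplectic leaves of $\Mc$, which replace coadjoint orbits for these nonlinear algebras.

For $\mathfrak{sl}_2(\RR)$ the leaves are the Virasoro coadjoint orbits, classified in
\cite{k}, \cite{lp} and \cite{se}. Ovsienko and Khesin \cite{ok} showed that a leaf of the
Gelfand--Dickey bracket is determined by the monodromy together with a homotopy class of
nondegenerate curves. Such classes were counted for closed curves by Little \cite{l} and by
B.~and M.~Shapiro \cite{ss}, and for $\mathfrak{sl}_3(\RR)$ with any monodromy by Khesin and
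Shapiro \cite{ks}. The higher topology of these spaces of curves is studied in \cite{gs}
and \cite{sa}. The leaves are treated by reduction from affine orbits in \cite{bn}, and
recent work on their symplectic geometry includes \cite{kh} and \cite{km}. These works
deal with principal nilpotents in split Lie algebras.

We allow any real simple $\g$, including complex ones, and any nonzero nilpotent $f$.
The answer is governed by the $\Theta$-positive structures which Guichard and Wienhard
\cite{gw} introduced in higher Teichm\"uller theory. Each such structure defines a convex
cone in $\g$, and we call $f$ \emph{positive} if one of these cones contains $f+\g^e$.
The magical nilpotents of \cite{bcggo} are examples. Let $G$ be the simply connected group
of $\g$. Our main result (Theorem~\ref{thm:main}) is that the following are equivalent:
\begin{itemize}
\item $f$ is not positive;
\item each conjugacy class of $G$ is the monodromy of exactly one symplectic leaf;
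\item over every subset of $G$, the inclusion of $\Mc$ into the space of all loops in $\g$
is a weak homotopy equivalence.
\end{itemize}
Positive nilpotents exist only in four families of real forms. So this classifies the
leaves, and gives their weak homotopy types, for all complex $\Wc$-algebras and for most
real ones. It covers, for instance, every non-principal nilpotent in $\mathfrak{sl}_n(\RR)$.

For positive $f$ we determine when two potentials can be joined by a path with fixed
monodromy (Theorems~\ref{thm:tight}, \ref{thm:herm} and~\ref{thm:rest}). The extra
invariants come from a Lie-theoretic form of disconjugacy. In these cases the leaves over a
conjugacy class become the components of a finite-dimensional space, which we do not list
class by class.

The proofs use the enlargement technique of Jurdjevic and Kupka \cite{jk}, expressed in
terms of Lie wedges \cite{hhl}. We show that enlargement preserves the homotopy type of
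the spaces of trajectories. Homotopy lifting for affine control systems is known when the
controlled directions are bracket generating \cite{bl}; here they form the proper
subalgebra $\g^e$. In the positive case we use the space of monotonic homotopy classes, as
in \cite{cks}. We also adapt two tools from the theory of nondegenerate curves: insertion
of loops and crossing of Bruhat cells \cite{gs}, \cite{l}, \cite{sa}.

\section{Definitions and preliminaries}

\subsection{Phase space and monodromy}

Let $\g$ be a real simple Lie algebra; a complex simple Lie algebra is regarded as a real
one. Let $G$ be the simply connected group of $\g$, with a Riemannian distance $d$.
Fix an $\mathfrak{sl}_2$-triple $\{e,h,f\}$ and let $\g=\bigoplus_j\g_j$ be the grading by
the eigenvalues of $\ad h$. Set $S^1=\RR/\ZZ$ and
\[
L\g=C^\infty(S^1,\g),\qquad \Mc=C^\infty(S^1,f+\g^e),
\]
with the $C^\infty$ topology. Elements of $\Mc$ are called \emph{potentials}.
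For $u\in L^1([0,1],\g)$ define the curve $\ga_u$ in $G$ and the \emph{monodromy} $\mu(u)$ by
\[
\ga_u^{-1}\ga_u'=u,\qquad \ga_u(0)=1,\qquad \mu(u)=\ga_u(1).
\]
The connected group $C^\infty(S^1,G)$ acts on $L\g$ by $u\mapsto\Ad(k^{-1})u+k^{-1}k'$.
Its orbits, the affine coadjoint orbits, are the preimages of the conjugacy classes
$\Oc\subset G$. The \emph{symplectic leaves} of $\Wc(\g,f)$ are the components of the
intersections $\Mc\cap\mu^{-1}(\Oc)$; see \cite{bn} and \cite{ok}. We take this standard
description as the definition. By a component we always mean a path component.

\subsection{Lie wedges and positivity}

The \emph{edge} of a closed convex cone $K\subset\g$ is the subspace $E(K)=K\cap(-K)$.
The cone is a \emph{Lie wedge} if $e^{\ad Y}K=K$ for all $Y\in E(K)$. The edge is then a
subalgebra. An intersection of Lie wedges is a Lie wedge.

Choose a Cartan subspace $\ag\ni h$ and a set $\Delta$ of simple restricted roots which
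are nonnegative on $h$. For $\Theta\subset\Delta$ let $\p_\Theta$ be the standard parabolic
subalgebra whose Levi factor has simple roots $\Delta\setminus\Theta$. Let $P\subset G$ be
its normalizer and $P^0$ the identity component of $P$. Denote by $U^+$ the unipotent radical
of $P$ and by $U$ the opposite one. For $\al\in\Theta$ let $\uu_{-\al}$ be the sum of the root
spaces with roots congruent to $-\al$ modulo the span of $\Delta\setminus\Theta$. It is an
irreducible module over the Levi factor.

\begin{defin}
A \emph{positive wedge} is a cone conjugate to one of the form
\[
K=\p_\Theta\oplus\cc,\qquad \cc=\bigoplus_{\al\in\Theta}\cc_\al,\qquad \Theta\ne\emptyset,
\]
where each $\cc_\al\subset\uu_{-\al}$ is a nonzero closed convex cone which contains no line
and is invariant under the identity component of the Levi subgroup. The element $f$ is
\emph{positive} if $f+\g^e$ lies in a positive wedge.
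\end{defin}

A positive wedge is invariant under $P^0$, so it is a Lie wedge. The existence of the cones
$\cc_\al$ is the definition of a $\Theta$-positive structure. We use the following results
of Guichard and Wienhard \cite{gw}; see in particular Theorems~1.1, 1.3, 1.4 and
Section~1.4 there.

\begin{enumerate}
\item[(P1)] Positive wedges exist exactly in the following cases: $\g$ is split and
$\Theta=\Delta$; or $\Theta$ is the set of long simple roots and $\g$ is Hermitian of tube
type, or $\mathfrak{so}(p,q)$ with $3\leqslant p<q$, or a real form of $F_4$, $E_6$, $E_7$,
$E_8$ with restricted root system $F_4$. Each $\cc_\al$ is unique up to sign,
$\dim\g_\al=1$ for $\al\in\Theta$, and $P$ is conjugate to its opposite.
\end{enumerate}
Let $w_0\in G$ represent the longest element of the Weyl group. The open dense double coset is
\[
\Omega=Pw_0P=U^+w_0P=Pw_0U^+=w_0UP.
\]
\begin{enumerate}
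\item[(P2)] The semigroup $U_{\geqslant0}\subset U$ generated by the sets $\exp\cc_\al$ is
closed, and its interior $U_{>0}$ lies in $\Omega$. For a suitable sequence
$\al_1,\dots,\al_r$ in $\Theta$, the map $(X_1,\dots,X_r)\mapsto\exp X_1\cdots\exp X_r$ is a
homeomorphism from the interior of $\prod\cc_{\al_i}$ onto $U_{>0}$.
\item[(P3)] There is an $\mathfrak{sl}_2$-triple $\{e_\Theta,h_\Theta,f_\Theta\}$ with
$f_\Theta\in\cc$ and $h_\Theta\in\ag$, such that $\al(h_\Theta)=2$ for $\al\in\Theta$ and
$\al(h_\Theta)=0$ for the other simple roots.
\end{enumerate}

Put $K_0=\RR_{\geqslant0}f+\g_{\geqslant-1}$.

\begin{lem}\label{lem:wedge}
Let $K$ be a Lie wedge containing $f+\g^e$. Then $K\supset K_0$. If $K\ne\g$, then
$E(K)=\p_\Theta$ with $\Theta\neq\emptyset$ and $\al(h)=2$ for all $\al\in\Theta$, and
$K\cap\big(\p_\Theta\oplus\bigoplus_{\al\in\Theta}\uu_{-\al}\big)$ is a positive wedge
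containing $K_0$.
\end{lem}

\begin{proof}
Since $K$ is closed, $\g^e\subset E(K)$. Let $j\geqslant-1$ and assume that
$\g_{\geqslant j+1}\subset E(K)$. For $Y\in\g_{j+2}$ and $t\in\RR$ we have
$e^{t\ad Y}f\equiv f+t[Y,f]$ modulo $\g_{\geqslant2j+2}\subset E(K)$. Letting
$t\to\pm\infty$ gives $[Y,f]\in E(K)$. As $\g_j\subset\g^e+[f,\g_{j+2}]$, descending
induction shows that $\g_{\geqslant-1}\subset E(K)$.

Hence $E(K)=\p_\Theta$ for some $\Theta$, and $\al(h)\geqslant2$ for $\al\in\Theta$. It
follows that $f\in\p_\Theta\oplus\bigoplus\uu_{-\al}$. The element $f$ and the subspace
$\g_{\geqslant0}$ generate $\g$, so $f\notin\p_{\{\al\}}$. Thus $f$ has a nonzero component in
every $\uu_{-\al}$, and this forces $\al(h)=2$. The cone $K\cap\bigoplus\uu_{-\al}$ contains
no line and is invariant under the connected Levi subgroup. The group $\exp\ag$ can contract
all the summands $\uu_{-\al}$ but one while fixing that one. So this cone is the sum of its
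projections to the summands.
\end{proof}

Let $K_f$ be the smallest Lie wedge containing $f+\g^e$. By the lemma, $K_f$ is a positive
wedge if $f$ is positive, and $K_f=\g$ otherwise. For split $\g$, the set $\Theta$ of $K_f$
equals $\Delta$ exactly when $f$ is principal.

\begin{example}
There are no positive elements if $\g$ is complex, or is $\mathfrak{sl}_n(\mathbb H)$,
$\mathfrak{sp}(p,q)$, or $\mathfrak{su}(p,q)$ with $p\ne q$. In the split algebras of types
$A$, $D$, $E$ and $G$ only the principal nilpotents are positive. In $\mathfrak{sp}_{2n}(\RR)$
with symplectic form $\omega$, the element $f$ is positive exactly when all its Jordan blocks
have even size and $\omega(v,fv)$ is definite on the space $\{v\mid hv=v\}$.
\end{example}

\section{Leaves of $\Wc(\g,f)$ for non-positive $f$}

\subsection{Regular paths}

From now on a \emph{cone} is a closed convex cone $K\subset\g$ containing $K_0$.
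A \emph{$K$-path} is an element of $L^1([0,1],\g)$ with values in $K$. We write $uv$ for the
concatenation of paths and $\cp X$ for the constant path with value $X$. Thus
$\mu(uv)=\mu(u)\mu(v)$ and $\mu\cp X=\exp X$. The path which equals $u$ on $[s,t]$ and
vanishes elsewhere is denoted by $u_{[s,t]}$. We do not distinguish $u$ from
$(u\circ\varphi)\varphi'$, where $\varphi$ is a nondecreasing piecewise linear map of $[0,1]$
onto itself. Linear interpolation between $\varphi$ and the identity joins these paths
without changing the monodromy.

The map $\mu$ is continuously differentiable on $L^1$, with
\[
d\mu_u(v)\,\mu(u)^{-1}=\int_0^1\Ad(\ga_u(t))\,v(t)\,dt.
\]
Call a $K$-path $u$ \emph{regular} if the subspaces $\Ad(\ga_u(t))E(K)$ span $\g$.
Equivalently, $d\mu_u$ is surjective on $C_c^\infty((0,1),E(K))$. The regular paths form an
open subset $\Rc(K)$ of the convex set of $K$-paths. A concatenation is regular if one of its
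factors is.

Every path with values in $\RR_{>0}f+\g_{\geqslant-1}$ is regular for every cone. Indeed,
suppose that $Y(t)=\Ad(\ga_u(t)^{-1})Y$ is orthogonal to $\g_{\geqslant-1}$ for all $t$, with
respect to the Killing form. Then $Y(t)\in\g_{\geqslant2}$ and $Y'=[Y,u]$. If $Y_j(t)$ is the
lowest component which is not identically zero, then the part of degree $j-2$ of this
equation gives $[Y_j,f]=0$. This is impossible for $j>0$, so $Y=0$.

The next lemma corrects small errors in the monodromy.

\begin{lem}\label{lem:corr}
Let $K\subset K'$ be cones, $D$ a compact metric space and $A\subset D$ a closed subset.
Let $w_x\in\Rc(K')$, $x\in D$, be a continuous family with $w_x\in\Rc(K)$ for $x\in A$.
There are $\delta>0$ and a continuous function $q=q(x,v,g)$, defined for
$\|v-w_x\|<\delta$ and $d(g,\mu(w_x))<\delta$, with values in a finite-dimensional subspace
of $C_c^\infty((0,1),E(K'))$, such that
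\[
\mu(v+q)=g,\qquad\text{and}\qquad q=0\quad\text{if}\quad\mu(v)=g.
\]
If $v$ is a $K'$-path, then $v+q\in\Rc(K')$. If $x\in A$ and $v$ is a $K$-path, then
$v+q\in\Rc(K)$.
\end{lem}

\begin{proof}
Locally in $x$ the map $d\mu_{w_x}$ has a continuous right inverse with values in a
finite-dimensional subspace of $C_c^\infty((0,1),E(K'))$. Near a point of $A$ we can use $E(K)$
instead of $E(K')$. A partition of unity gives right inverses $\rho_x$ on all of $D$ which are
$E(K)$-valued for $x\in A$. Apply the implicit function theorem to the equation
$\mu(v+\rho_xY)=g$ for $Y\in\g$. If $\delta$ is small, then $d\mu\circ\rho_x$ stays invertible
at the solution, and this gives regularity.
\end{proof}

A continuous injection $\mathcal X\to\mathcal X'$ of spaces over $G$ will be called a
\emph{fibrewise equivalence} if it is a weak homotopy equivalence over every subset of $G$.
This holds if each map of pairs $(D^k,S^{k-1})\to(\mathcal X',\mathcal X)$, $k\geqslant0$,
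can be deformed into $\mathcal X$ through maps of pairs with the same projection to $G$.

\begin{lem}\label{lem:smooth}
The inclusions $\Mc\to\Rc(K_0)$ and $L\g\to\Rc(\g)$ are fibrewise equivalences.
\end{lem}

\begin{proof}
Let $\Ac$ be the space of smooth loops in $\RR_{>0}f+\g_{\geqslant-1}$ whose Taylor series at
$t=0$ has values in $f+\g^e$. Let $\mathcal G$ be the group of smooth loops in
$\exp(\RR h)\exp(\g_{\geqslant1})$ which agree with $1$ to infinite order at $t=0$. This group
is contractible, and its action preserves $\mu$. A unique loop in $\exp(\RR h)$ makes the
coefficient of $f$ in $u\in\Ac$ equal to $1$. Since
$\g_{\geqslant-1}=\g^e\oplus[f,\g_{\geqslant1}]$, the Drinfeld--Sokolov recursion in the degree
then gives a unique loop in $\exp(\g_{\geqslant1})$ which takes the result into $\Mc$. This
loop is a differential polynomial in its input, and the same uniqueness holds for Taylor
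series. So $\Mc\times\mathcal G\to\Ac$ is a homeomorphism, and $\Mc\to\Ac$ is a fibrewise
equivalence.

The set $\Ac$ is convex, is dense among the $K_0$-paths, and is stable under addition of
elements of $C_c^\infty((0,1),E(K_0))$. Let $w\colon(D^k,S^{k-1})\to(\Rc(K_0),\Ac)$ be given.
By convexity its boundary values extend to a continuous map $D^k\to\Ac$, which is
$L^1$-close to $w$ near $S^{k-1}$. Combine this extension, by a partition of unity, with
constant approximations of $w$ on small open sets away from the boundary. We get a continuous
map $v\colon D^k\to\Ac$ which equals $w$ on $S^{k-1}$ and is as close to $w$ as we wish.
Correcting the segments $(1-s)w_x+sv_x$ by Lemma~\ref{lem:corr} gives the required
deformation. The same argument applies to $L\g\to\Rc(\g)$.
\end{proof}

\subsection{Comparison theorem}

Let $K$ be a cone and $\la$ a $K$-path which is \emph{closed}, that is, $\mu(\la)=1$.
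In this section we only need $\la=0$; the general case is used in Section~\ref{sec:rest}.
Consider the curves $s\mapsto\mu(\sigma_s)$, $s\in[0,1]$, where $\sigma_s$ is a continuous
family of $K$-paths and $\sigma_0$ is a power of $\la$. Let $\mathcal S$ be the set of their
uniform limits, and put
\[
K^\la=\{X\in\g\mid\text{the curve } s\mapsto\exp sX\text{ belongs to }\mathcal S\}.
\]

\begin{lem}\label{lem:sat}
The set $K^\la$ is a Lie wedge containing $K$.
\end{lem}

\begin{proof}
The families $\cp{sX}$ show that $K\subset K^\la$. The set $\mathcal S$ is closed under
pointwise products, under uniform limits, and under substitution of continuous maps
$\varphi\colon[0,1]\to[0,1]$ with $\varphi(0)=0$. By the Trotter formula, $K^\la$ is a closed
convex cone. Let $X,\pm Y\in K^\la$ and $\varphi_n(s)=\min(ns,1)$. The curves
$\exp(\varphi_n(s)Y)\exp(sX)\exp(-\varphi_n(s)Y)$ lie in $\mathcal S$ and converge uniformly
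to $\exp(s\,e^{\ad Y}X)$.
\end{proof}

\begin{prop}\label{prop:enl}
Let $K\subset K'\subset K^\la$ be cones, and let $D$, $A$ and $w_x$ be as in
Lemma~\ref{lem:corr}. For some $n$, the family $\la^nw_x$ can be deformed in $\Rc(K')$, with
fixed monodromies, to a family in $\Rc(K)$. The paths with $x\in A$ stay in $\Rc(K)$ throughout.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:corr}, for small $\tau>0$ we can deform $w_x=\cp0w_x$ in the required way to
a family $\cp{\tau f}v_x$ with $v_x$ regular. A closed path can be slid along $\cp{\tau f}$.
So it is enough to deform $\cp{\tau f}\la^nv_x$. Fix $\tau$.

We claim that $\ga_{v_x}(t)$ can be approximated, uniformly on $D\times[0,1]$, by
$\mu(R_{x,t})$, where $R_{x,t}$ is a continuous family of $K$-paths and $R_{x,0}=\la^n$ for
some $n$. First approximate $v_x$ by a finite sum $\sum\varphi_j(x)v_j$, where the $\varphi_j$
form a partition of unity and the $v_j$ are step functions with values in $K'$. The Trotter
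formula then approximates $\ga_{v_x}(t)$ by a product
\[
\exp\big(c_1(x,t)X_1\big)\cdots\exp\big(c_r(x,t)X_r\big),\qquad X_i\in K',
\]
where the $c_i$ are continuous, $0\leqslant c_i\leqslant1$ and $c_i(x,0)=0$. Since
$X_i\in K^\la$, we can choose families $\sigma^i_s$ with $\mu(\sigma^i_s)$ as close to
$\exp sX_i$ as we wish. The concatenation
$R_{x,t}=\sigma^1_{c_1(x,t)}\cdots\sigma^r_{c_r(x,t)}$ proves the claim.

Apply Lemma~\ref{lem:corr} to the single path $\cp{\tau f}\in\Rc(K)$. If the approximation is
good enough, we get a continuous family $\kappa_{x,t}\in\Rc(K)$ such that
\[
\mu(\kappa_{x,t})=\exp(\tau f)\,\ga_{v_x}(t)\,\mu(R_{x,t})^{-1},\qquad
\kappa_{x,0}=\cp{\tau f}.
\]
Now consider the paths
\[
\kappa_{x,t}\,R_{x,t}\,(v_x)_{[t,1]},\qquad 0\leqslant t\leqslant1.
\]
They are regular, and their monodromy does not depend on $t$. For $t=0$ they equal
$\cp{\tau f}\la^nv_x$. They are $K$-paths if $t=1$ or $x\in A$.
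\end{proof}

\begin{thm}\label{thm:comp}
For every $f$, the inclusion $\Mc\to\Rc(K_f)$ is a fibrewise equivalence.
\end{thm}

\begin{proof}
Take $K=K_0$, $K'=K_f$ and $\la=0$. Lemmas~\ref{lem:wedge} and~\ref{lem:sat} give
$K\subset K'\subset K^\la$. Apply Proposition~\ref{prop:enl} and Lemma~\ref{lem:smooth}.
\end{proof}

\begin{thm}\label{thm:flex}
Suppose that $f$ is not positive. Then $\Mc\to L\g$ is a fibrewise equivalence.
In particular, every fibre of $\mu\colon\Mc\to G$ has the weak homotopy type of the based
loop space of $G$. Every affine coadjoint orbit contains exactly one symplectic leaf of
$\Wc(\g,f)$, and the inclusion of the leaf into the orbit is a weak homotopy equivalence.
\end{thm}

\begin{proof}
Here $K_f=\g$. Both $\Mc$ and $L\g$ map to $\Rc(\g)$ by fibrewise equivalences, so the first
claim follows. The based loop group acts simply transitively on each fibre of $L\g\to G$, and
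the affine coadjoint orbits are connected.
\end{proof}

\section{Disconjugate potentials}

In this section $K=\p_\Theta\oplus\cc$ is any positive wedge containing $f+\g^e$, and
\emph{path} means $K$-path. Since $\pi_1(G)=\pi_2(G)=0$, we can set
\[
\Pi=\pi_1(P^0)\cong\pi_2(G/P).
\]

\subsection{Classes of paths}

A \emph{class} is a component of a fibre of $\mu\colon\Rc(K)\to G$. Let $\Gamma=\Gamma(K)$ be
the set of classes. For $w\in\Rc(K)$, Lemma~\ref{lem:corr} gives a section
$g\mapsto[w+q(w,g)]$ of $\Gamma$ near $\mu(w)$. If $v$ is near $w$, then $[v]$ lies on this
section: correct the segment from $w$ to $v$ so that its monodromy is $\mu(v)$. Hence the germ
of the section depends only on $[w]$. These sections define a topology on $\Gamma$, in general
not Hausdorff, for which $\Rc(K)\to\Gamma$ is continuous and $\Gamma\to G$ is a local
homeomorphism.

By Theorem~\ref{thm:comp}, the points of $\Gamma(K_f)$ are the components of the fibres of
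$\mu\colon\Mc\to G$. The local sections also show that the leaves over a conjugacy class $\Oc$
correspond to the components of the part of $\Gamma(K_f)$ over $\Oc$.

Paths act on $\Gamma$ continuously from both sides by concatenation. The action of a path does
not change when it is deformed with fixed monodromy. A closed path can be slid along any
other path, so it acts in the same way from the left and from the right. Paths with values in
$\p_\Theta$ act invertibly. This gives left and right actions of the universal cover
$\widetilde P^0$ of $P^0$, and an action of $\Pi$ on the fibres of $\Gamma$.
The following two properties hold because $\Gamma\to G$ is a local homeomorphism.
\begin{enumerate}
\item[(D1)] Let $\xi\in\Gamma$. For every path $\nu$ of small enough norm we have
$\xi=\xi'\nu=\nu\xi''$, with $\xi'$ and $\xi''$ close to $\xi$.
\item[(D2)] Let $\xi,\eta\in\Gamma$. Every class close enough to $\xi\eta$ equals $\xi\eta'$
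with $\eta'\in\Gamma$.
\end{enumerate}
The monodromies of small regular paths fill a nonempty open set. So in (D1) we can choose
$\nu$ in such a way that $\xi'$ lies over $\Omega$.

\subsection{Short and tight classes}

A \emph{chart} is a left translate of $\Omega$. Its components have the form $yUP^0$.
A \emph{$K$-curve} is a left translate of the curve $\ga_w$ of a path $w$. Since $\cc$
contains no line, there is a homomorphism $\ell\colon U\to\RR$ whose differential satisfies
$d\ell(X)\geqslant|X|$ on $\cc$.

\begin{lem}\label{lem:chart}
\begin{enumerate}
\item[\rm(i)] An absolutely continuous curve $y\,n(t)p(t)$ with $n(t)\in U$ and $p(t)\in P^0$
is a $K$-curve if and only if $n^{-1}n'\in\cc$. In that case the length of $n$ is at most
$\ell(n(0)^{-1}n(1))$. In particular, if a $K$-curve in a chart has a closed projection to
$G/P$, then this projection is constant.
\item[\rm(ii)] If moreover the corresponding path $w$ is regular, then
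$n(0)^{-1}n(1)\in U_{>0}$ and $\mu(w)\in\Omega$.
\item[\rm(iii)] A uniform limit of $K$-curves in $\Omega$ lies in $\Omega$ if its two ends do.
\end{enumerate}
\end{lem}

\begin{proof}
The corresponding path is $\Ad(p^{-1})(n^{-1}n')+p^{-1}p'$, and $K$ is invariant under $P^0$.
This proves (i). As $U_{\geqslant0}$ is closed, it contains $n(0)^{-1}n(1)$. If $w$ is regular,
then Lemma~\ref{lem:corr} shows that it also contains all nearby points of $U$. Now (ii)
follows from (P2). In (iii) we may assume that all the curves lie in one component $yUP^0$.
By (i) their $U$-parts have bounded length, so they stay in a compact subset of $U$.
\end{proof}

By (ii), the elements $\exp\ve f$ with small $\ve>0$ lie in a component $\Omega_0$ of $\Omega$.
Call a path $w$ \emph{short} if $\mu(w)\in\Omega$ and the curve $\exp(\ve f)\ga_w$ lies in
$\Omega$ for all small $\ve>0$. Then $\mu(w)\in\Omega_0$.

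\begin{lem}\label{lem:short}
\begin{enumerate}
\item[\rm(i)] Among the paths with monodromy in $\Omega$, the short ones form an open and
closed subset. The bound on $\ve$ can be chosen locally uniformly.
\item[\rm(ii)] If $wv$ is short and $w$ is regular, then $w$ is short.
\item[\rm(iii)] Regular paths of small norm are short.
\end{enumerate}
\end{lem}

\begin{proof}
A path with monodromy in $\Omega$ has a convex neighbourhood $\mathcal N$ such that
$\exp(\ve f)\mu(w)\in\Omega$ for $w\in\mathcal N$ and $0\leqslant\ve\leqslant\ve_0$. On the
connected set $(0,\ve_0]\times\mathcal N$ the condition $\exp(\ve f)\ga_w\subset\Omega$ is open,
and it is closed by Lemma~\ref{lem:chart}(iii). This proves (i). Part (ii) follows from
Lemma~\ref{lem:chart}(ii). So does (iii), because the curves of the regular paths $w$ and
$\cp{\ve f}w_{[0,t]}$ lie in the chart $UP$.
\end{proof}

Thus we can speak of short classes.

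\begin{prop}\label{prop:short}
The short classes over any point of $\Omega_0$ form one free $\Pi$-orbit.
\end{prop}

\begin{proof}
We have $\Omega_0=U^+\exp(\ve f)P^0$, and the actions of $\widetilde P^0$ preserve shortness by
Lemma~\ref{lem:short}(i). So short classes exist over every point of $\Omega_0$. For small
$\ve$, the homotopy class of $\exp(\ve f)\ga_w$ in $\Omega_0\cong U\times P^0$, with fixed ends,
does not change under a deformation of $w$ with fixed monodromy. Hence $\Pi$ acts freely.

Take two short classes over the same point. By Lemmas~\ref{lem:corr} and~\ref{lem:short}(i)
they have representatives $\cp{\ve f}w_i$, $i=1,2$, where $w_i$ also begins with $\cp{\ve f}$
and $\exp(\ve f)\ga_{w_i}\subset\Omega$. The first factor keeps these paths regular, so we may
deform $w_i$ through arbitrary paths with fixed monodromy. Write
\[
\exp(\ve f)\ga_{w_i}(t)=y\,n_i(t)\,p_i(t),\qquad n_i(0)=1.
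\]
The curves $n_1$ and $n_2$ have the same ends, and so do $p_1$ and $p_2$. By
Lemma~\ref{lem:chart}(ii), $n_i(t)\in U_{>0}$ for $t>0$.

By (P2), each $n\in U_{>0}$ is the monodromy of a $\cc$-valued path
$s(n)=\cp{X_1}\cdots\cp{X_r}$ which depends continuously on $n$. Its norm is at most $\ell(n)$.
Replace the part of $n_i$ over $[0,t]$ by the curve of $s(n_i(t))$. By the norm bound, this
family is continuous at $t=0$ as well. It deforms $n_i$ to the curve of $s(n_i(1))$. So we may
assume that $n_1=n_2$. Finally, reparametrize so that $n_i$ is traversed before $p_i$. The two
classes then differ by the element of $\Pi$ formed by $p_1$ and $p_2$.
\end{proof}

Call a class \emph{tight} if it lies in the closure of the set of short classes. Call a
potential $u$ \emph{disconjugate} if $\ga_u(t)\in\Omega$ for $0<t<1$. This means that the flag
$\ga_u(t)P$ is transverse to the initial flag for these $t$.

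\begin{thm}\label{thm:tight}
A potential is disconjugate if and only if its class is tight. Tight classes over $g$ exist
if and only if $g\exp(-\ve f)\in\Omega_0$ for all small $\ve>0$, and in that case they form
one free $\Pi$-orbit.
\end{thm}

\begin{proof}
By (D2) and Lemma~\ref{lem:short}(ii),
\begin{equation}\label{factor}
\text{if }\xi,\eta\in\Gamma\text{ and }\xi\eta\text{ is tight, then }\xi\text{ is short.}
\end{equation}
Every restriction of a potential $u$ to an interval is regular. If $[u]$ is tight, then
$u_{[0,t]}$ is therefore short for $0<t<1$, and $u$ is disconjugate. Conversely, let $u$ be
disconjugate. By Lemma~\ref{lem:short}, the path $u_{[0,t]}$ is short for small $t>0$, and
hence for all $t\in(0,1)$. So $[u]$ is tight.

By (D1) and \eqref{factor}, a tight class over $g$ equals $\xi_\ve\cp{\ve f}$ for all small
$\ve>0$, where $\xi_\ve$ is short. This gives the condition on $g$. Together with
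Proposition~\ref{prop:short} it also shows that $\Pi$ acts transitively. An element of $\Pi$
which fixes a tight class fixes all nearby classes, including short ones, so it is trivial.
Finally, suppose that $g$ satisfies the condition, and take a short class $\xi$ over
$g\exp(-\ve f)$. Then $\xi\cp{tf}$ is short for $0\leqslant t<\ve$, so $\xi\cp{\ve f}$ is tight.
\end{proof}

\subsection{Wall crossing}

Let $Z$ be the centralizer of $\ag$ in $G$ and $B=ZN$ the minimal parabolic subgroup. Then
$N\subset P^0$ and $P=ZP^0$. Let $\al\in\Theta$. Contraction by $\exp\ag$ shows that the
projection of $\cc_\al$ to the line $\g_{-\al}$ lies in $\cc_\al$. This projection is nonzero,
because $\cc_\al$ spans $\uu_{-\al}$. So $K$ projects onto a ray
$\RR_{\geqslant0}f_\al\subset K$. Choose $e_\al\in\g_\al$ with $[e_\al,f_\al]=\al^\vee$ and set
\[
X_\al=f_\al-e_\al\in K,\qquad m_\al=\exp\pi X_\al\in Z.
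\]
The element $m_\al$ acts on a root space $\g_\be$ by the scalar $(-1)^{\be(\al^\vee)}$.

The Bruhat cells $BwB$ outside $\Omega$ have codimension at least two, except for the
\emph{walls} $Bw_0s_\al B$ with $\al\in\Theta$. Up to left and right translation by $N$, a
point of this wall has the form $x\exp(\frac\pi2X_\al)$ with $x\in Zw_0$. The tangent space to
the wall at this point, translated to $\g$ from the left, is the sum of all $\ag$-weight spaces
except $\g_{-\al}$. Hence all transverse $K$-curves cross the wall in the same direction as the
arc $x\exp(\theta X_\al)$, $0\leqslant\theta\leqslant\pi$. A calculation in ${\rm SL}_2$ shows
that this arc lies in $\Omega$ for $\theta\ne\pi/2$.

A \emph{sheet} is a component of the part of $\Gamma$ over $\Omega$. The group $U^+\times P^0$
acts simply transitively on each component of $\Omega$. So the sheets are the orbits of
$U^+\times\widetilde P^0$, and each sheet covers a component of $\Omega$ with fibres which are
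$\Pi$-orbits. The short classes form a sheet $\Sigma_0$.

Given a sheet $\Sigma$, choose $\xi\in\Sigma$ over a point of $Zw_0$. Denote by $\Sigma\al$ the
sheet containing $\xi\cp{\pi X_\al}$. Two choices of $\xi$ differ by the left action of
$\widetilde P^0$, so $\Sigma\al$ is well defined. We say that a class \emph{contains} a path
$v$ if it equals $\xi vv'$ for some $\xi\in\Gamma$ and some path $v'$.

\begin{lem}\label{lem:sheet}
Every sheet has the form $\Sigma_0\al_1\cdots\al_k$ with $k\geqslant0$ and $\al_j\in\Theta$.
A class in this sheet contains each of the paths $\cp{\pi X_{\al_j}}$. Every class which is
not tight contains $\cp{\pi X_\al}$ for some $\al\in\Theta$.
\end{lem}

\begin{proof}
Sheets are open, so a given sheet contains a class $\kappa v$, where $\kappa$ is a short class
and $v$ is a step function. Move $\kappa$ slightly. By Sard's theorem we can arrange that the
curve $\mu(\kappa)\ga_v$ has its vertices in $\Omega$, misses the cells of codimension at least
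two, and is transverse to the walls. The class $\kappa v_{[0,t]}$ then changes sheet only at
finitely many crossings.

Suppose that it passes from $\Sigma$ to $\Sigma'$ at a class $\zeta$. After translation by $N$
we may assume that $\zeta$ lies over $x\exp(\frac\pi2X_\al)$. The local section through $\zeta$
lies in $\Sigma$ on one side of the wall and in $\Sigma'$ on the other. For small $\ve$ we thus
have $\zeta=\zeta'\cp{\ve X_\al}$ with $\zeta'\in\Sigma$, and $\zeta\cp{\ve X_\al}\in\Sigma'$.
Take $\xi\in\Sigma$ over $x$. The class $\xi\cp{(\frac\pi2-\ve)X_\al}$ lies in $\Sigma$ over the
same point as $\zeta'$. It equals $\zeta'$ after we change $\xi$ by an element of $\Pi$. Hence
$\Sigma'=\Sigma\al$.

Every class in $\Sigma\al$ is a translate of $\xi\cp{\pi X_\al}$ by $U^+\times\widetilde P^0$,
so the second claim follows by induction. By (D1), a class which is not tight equals $\xi'\nu$
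with $\xi'$ in a sheet other than $\Sigma_0$. This gives the last claim.
\end{proof}

Finally, suppose that $Y\in K$ and $\Ad(m_\al)Y=-Y$. The monodromy of the path
\begin{equation}\label{absorb}
\cp{tY}\cp{\pi X_\al}\cp{tY},\qquad t\geqslant0,
\end{equation}
does not depend on $t$. So all these paths act on $\Gamma$ in the same way as $\cp{\pi X_\al}$.

\section{Leaves of $\Wc(\g,f)$ for $|\Theta|=1$}

Let $K$ be a positive wedge containing $f+\g^e$, with $\Theta=\{\al\}$. Then $\g$ is Hermitian
of tube type and $G/P$ is the Shilov boundary. Write $m=m_\al$. For $K=K_f$ the following
theorem describes the image of $\mu\colon\Mc\to G$ and the components of its fibres.

\begin{thm}\label{thm:herm}
The image of $\Gamma$ in $G$ is the interior of the closure of
$\bigcup_{j\geqslant0}\Omega_0m^j$. It does not contain $1$. Over each point of the image,
either all classes are tight or there is exactly one class.
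\end{thm}

\begin{proof}
By Lemma~\ref{lem:sheet} the sheets are the $\Sigma_0\al^j$ with $j\geqslant0$, and
$\Sigma_0\al^j$ lies over $\Omega_0m^j$. The group $P/P^0=\pi_1(G/P)$ is infinite for the Shilov
boundary of a tube domain. It is generated by $m$, because $G/P$ has just one Bruhat cell of
dimension one. So the components $\Omega_0m^j$, $j\in\ZZ$, are distinct. There is therefore at
most one $\Pi$-orbit over each point of $\Omega$. By (D1) the same holds over each point of $G$.

The image is open, and it meets the dense set $\Omega$ in $\bigcup_{j\geqslant0}\Omega_0m^j$.
So it lies in the interior of the closure of this union. Conversely, if $g$ is in that interior,
then $g\mu(\nu)^{-1}$ is in the union for a suitable small path $\nu$, and $g$ is in the image.
The image is an open subsemigroup which misses $\Omega_0m^{-1}$. Hence it cannot contain $1$.

It remains to show that $\Pi$ fixes the classes which are not tight. Up to finite covers, the
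Shilov boundaries are ${\rm U}(n)$, ${\rm U}(2n)/{\rm Sp}(n)$, $S^1\times S^{q-1}$ with
$q\geqslant4$, $S^1\times E_6/F_4$ and ${\rm U}(n)/{\rm O}(n)$. So $\Pi$ is trivial unless
$\g=\mathfrak{sp}_{2n}(\RR)$ with $n\geqslant2$. In that case $P^0$ retracts onto ${\rm SO}(n)$.
The group $\Pi$ is generated by $\cp{2\pi Y}$, where $Y=E_{n-1,n}-E_{n,n-1}$ lies in the Levi
factor $\mathfrak{gl}_n(\RR)$. We have $\Ad(m)Y=-Y$ and $\Ad(\exp\pi Y)X_\al=X_\al$. The second
relation allows us to slide $\cp{\pi Y}$ along $\cp{\pi X_\al}$ with fixed monodromy. Taking
$t=\pi$ in \eqref{absorb}, we see that $\cp{\pi X_\al}$ acts as $\cp{2\pi Y}\cp{\pi X_\al}$.
Now apply Lemma~\ref{lem:sheet}.
\end{proof}

\section{Leaves of $\Wc(\g,f)$ for $|\Theta|\geqslant2$}\label{sec:rest}

Let $f$ be positive, $K=K_f$ and $|\Theta|\geqslant2$. By (P1), a proper subset of $\Theta$
carries a positive structure only if $\g$ is split of type $B_n$, $C_n$ or $F_4$ and $f$ is
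principal. That subset is then the set $\Theta'$ of long simple roots. We call this the
\emph{nested} case, and we treat $C_2$ as $B_2$.

In the nested case let $K'$ be the smallest Lie wedge containing $K$ and $\p_{\Theta'}$.
The cones for $\Theta'$ can be chosen to contain the vectors $f_\al$, $\al\in\Theta'$.
So Lemma~\ref{lem:wedge} shows that $K'$ is a positive wedge with edge $\p_{\Theta'}$.
In all other cases put $K'=\g$, so that $\Gamma(K')=G$.

Let $\be\in\Theta$. The element $m_\be^2$ is central, so the group $\exp(\RR X_\be)$ is compact
if $\g$ is not Hermitian. The only Hermitian algebra which occurs here is
$\mathfrak{sp}_{2n}(\RR)$. In that case the group is compact for short $\be$, because it is
conjugate into ${\rm SU}(n)$. By a \emph{root loop} we mean a path $\la=\cp{2TX_\be}$ with
$\be\in\Theta$, $T>0$ and $\exp TX_\be=1$.

\begin{lem}\label{lem:loop}
\begin{enumerate}
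\item[\rm(i)] For every root loop $\la$ we have $K^\la\supset K'$, and no class $\la\xi$ is tight.
\item[\rm(ii)] A class containing $\cp{\pi X_\al}$ is fixed by some root loop, unless $\al$ is
the short simple root in the nested case $B_n$.
\item[\rm(iii)] Suppose that each of the classes $\xi_1$ and $\xi_2$ is fixed by a root loop.
If their images in $\Gamma(K')$ coincide, then $\xi_1=\xi_2$.
\end{enumerate}
\end{lem}

\begin{proof}
The families $\cp{(2nT-s)X_\be}$ with large $n$ show that $-X_\be\in K^\la$. So the edge of
$K^\la$ is strictly larger than $\p_\Theta$. Lemmas~\ref{lem:sat} and~\ref{lem:wedge} and (P1)
now give $K^\la\supset K'$. By (D1) we can write $\la\xi=\xi'\la\eta$ with
$\xi',\eta\in\Gamma$. If this class were tight, then $\xi'\la$ would be short by
\eqref{factor}. The curve of $\la$ would then lie in a chart, contrary to
Lemma~\ref{lem:chart}(i). This proves (i).

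Apart from the stated exception, the Dynkin diagrams in (P1) show that $\al$ has a neighbour
$\be\in\Theta$ with $\be(\al^\vee)$ odd. For $\mathfrak{sp}_{2n}(\RR)$ this neighbour can be
chosen short. Take $Y=X_\be$ and $t=T$ in \eqref{absorb}. This proves (ii).

Suppose that $\la_i\xi_i=\xi_i$ for $i=1,2$. Apply Proposition~\ref{prop:enl} with $D=[0,1]$ and
$A=\{0,1\}$ to each of the two loops. We get $\la_1^n\xi_1=\la_1^n\xi_2$ and
$\la_2^k\xi_1=\la_2^k\xi_2$ for some $n$ and $k$. The first relation reads
$\xi_1=\la_1^n\xi_2$. The actions of closed paths commute, so $\la_2$ also fixes $\xi_1$.
The second relation then gives $\xi_1=\xi_2$.
\end{proof}

\begin{thm}\label{thm:rest}
Let $f$ be positive with $|\Theta|\geqslant2$.
\begin{enumerate}
\item[\rm(i)] Outside the nested case, for every $g\in G$ the potentials with monodromy $g$
which are not disconjugate form a nonempty connected set.
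\item[\rm(ii)] In the nested case, two potentials which are not disconjugate can be joined by
a path with fixed monodromy if and only if they have the same class in $\Gamma(K')$.
\end{enumerate}
\end{thm}

\begin{proof}
In case (i), Lemmas~\ref{lem:sheet} and~\ref{lem:loop} show that at most one class over $g$ is
not tight. Proposition~\ref{prop:enl}, with $K'=\g$, a root loop $\la$, and $D$ a point, gives a
class $\xi$ over $g$. The class $\la\xi$ is not tight. Now apply Theorems~\ref{thm:comp}
and~\ref{thm:tight}.

For (ii), let $\xi_1$ and $\xi_2$ be classes which are not tight and have the same image in
$\Gamma(K')$. We must show that they are equal. The map $\Gamma\to\Gamma(K')$ is continuous, so
by (D1) we may assume that they lie over $\Omega$. Lemmas~\ref{lem:sheet} and~\ref{lem:loop}
give $\xi_1=\xi_2$, unless the type is $B_n$ and one of the classes lies in a sheet
$\Sigma_0\delta^j$, where $\delta$ is the short simple root.

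Suppose so. Since $X_\delta\in\p_{\Theta'}$, the classes in $\Sigma_0\delta^j$ have short images
in $\Gamma(K')$. A class containing $\cp{\pi X_\al}$ with $\al$ long does not have a short image,
by Lemma~\ref{lem:chart}(i) for $K'$. Hence we may assume that $\xi_1\in\Sigma_0\delta^j$ and
$\xi_2\in\Sigma_0\delta^k$ with $j\leqslant k$. After a common translation, both lie over a point
of $Zw_0$. Then $m_\delta^{k-j}\in P^0=\exp(\ag)N$, so $m_\delta^{k-j}=1$. As $P^0$ is simply
connected, each sheet has one class over this point, and
$\xi_2=\xi_1\cp{(k-j)\pi X_\delta}$. The connected subgroup with Lie algebra $\p_{\Theta'}$
retracts onto the circle $\exp(\RR X_\delta)$. By Proposition~\ref{prop:short} its fundamental
group acts freely on the short classes of $\Gamma(K')$. Therefore $j=k$ and $\xi_1=\xi_2$.
\end{proof}

The invariant in (ii) is itself determined by our results. The wedge $K'$ is the wedge $K_f$ of
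the triple (P3) for $\Theta'$, and this triple is not nested. So $\Gamma(K')$ is described by
Theorems~\ref{thm:tight}, \ref{thm:herm} and~\ref{thm:rest}(i).

\begin{cor}
In the situation of Theorem~\ref{thm:rest}{\rm(i)}, over each conjugacy class of $G$ there is
exactly one symplectic leaf which contains a potential that is not disconjugate.
\end{cor}

\begin{proof}
The classes which are not tight form an open subset of $\Gamma$ which maps bijectively, and
hence homeomorphically, onto $G$. Conjugacy classes are connected.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $f$ be a nonzero nilpotent element of a real simple Lie algebra $\g$. The following
conditions are equivalent.
\begin{enumerate}
\item[\rm(i)] The element $f$ is not positive.
\item[\rm(ii)] The inclusion $\Mc\to L\g$ is a weak homotopy equivalence over every subset of $G$.
\item[\rm(iii)] Monodromy is a bijection from the set of symplectic leaves of $\Wc(\g,f)$ onto
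the set of conjugacy classes of $G$.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem~\ref{thm:flex} shows that (i) implies (ii). Since the affine coadjoint orbits are
connected, (ii) implies (iii). Now let $f$ be positive and $K=K_f$. We show that (iii) fails.

If $|\Theta|=1$, then no leaf has monodromy $1$, by Theorem~\ref{thm:herm}. If
$|\Theta|\geqslant2$, take the triple in (P3) and the path $w=\cp{\pi(f_\Theta-e_\Theta)}$. Its
monodromy $z$ is central, because the eigenvalues of $\ad h_\Theta$ are even. The path $w$ is a
potential for this triple, whose Slodowy slice lies in $K$. So all its restrictions to
intervals are regular. A calculation in ${\rm SL}_2$ gives
$\ga_w(t)\in P^0\exp(\ve f_\Theta)P^0\subset\Omega$ for $0<t<1$. As in the proof of
Theorem~\ref{thm:tight}, the class $[w]$ is tight. For a root loop $\la$, the class $\la[w]$ also
lies over $z$, and it is not tight. By Theorem~\ref{thm:comp}, the conjugacy class $\{z\}$ is the
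monodromy of at least two leaves.
\end{proof}

\end{document}
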